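\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{enumitem,amssymb,amsthm,esint}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\m}{\mathsf{m}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title[Geodesic flow, transport maps and Liouville's theorem]{Geodesic flow, transport maps and Liouville's theorem on $\RCD$ spaces}
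\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on every $\RCD(K,N)$-space with $N<\infty$, collapsed or not, almost every tangent vector is the velocity of exactly one maximal local geodesic. The resulting local flow preserves the Liouville measure and is symplectic almost everywhere. On non-collapsed spaces without boundary almost every geodesic is infinite. For Alexandrov spaces the flow was obtained by Kapovitch--Lytchak--Petrunin (\emph{J. Eur. Math. Soc.} 2021) and Bru\`e--Mondino--Semola (\emph{Geom. Funct. Anal.} 2023).

We also prove that at almost every point the exponential map identifies Lebesgue null sets with the null sets of the reference measure. This refines the measure rigidity of $\RCD$ spaces due to Kell (\emph{Adv. Math.} 2017). Finally, optimal maps between absolutely continuous measures are shown to be approximately differentiable and to solve the Jacobian equation.
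\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a Riemannian manifold an optimal transport map is found by differentiating a potential and applying the exponential map. The theory of transport maps on spaces with generalized Ricci curvature bounded from below was built so as to avoid the second step. Gigli--Rajala--Sturm \cite{GRS16} obtained transport maps on $\RCD(K,N)$-spaces from estimates on interpolating measures. Kell \cite{Kel17} extended this to all essentially non-branching, qualitatively non-degenerate spaces, and deduced that on such spaces the metric determines the null sets of the reference measure.

In the smooth case these facts have a common cause. A geodesic is determined by its velocity, and the geodesic flow preserves a measure which depends only on the metric. We ask whether this remains true under a synthetic Ricci bound.

One can only hope for an answer almost everywhere, since on a typical convex surface most points are not interior to any geodesic \cite{Zam82}. For Alexandrov spaces, Kapovitch--Lytchak--Petrunin \cite{KLP21} proved that the flow exists for all times and preserves the Liouville measure, provided that the so-called metric measure boundary vanishes. Bru\`e--Mondino--Semola \cite{BMS23} proved this vanishing on all non-collapsed $\RCD(K,N)$-spaces without boundary, which settled the Alexandrov case. However, the construction of the flow in \cite{KLP21} rests on triangle comparison, and a Ricci bound gives nothing of that kind. Even angles between geodesics may fail to exist \cite{CN13}. Deng \cite{Den25} showed that geodesics in $\RCD(K,N)$-spaces do not branch, but this does not prevent distinct geodesics from having the same velocity.

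Let $(M,d,\m)$ be an $\RCD(K,N)$-space of essential dimension $n$. At almost every point there is a Euclidean tangent space $T_xM$. The \emph{Liouville measure} $\cL$ on $TM$ is the integral of the Lebesgue measures of the fibers with respect to $\cH^n$; see Section \ref{sec:prelim}. Our main result is the following.

\begin{thm*}[see Theorems \ref{thm:unique}, \ref{thm:liouville}, \ref{thm:complete} and Corollary \ref{cor:symplectic}]
Let $(M,d,\m)$ be an $\RCD(K,N)$-space with $N\in(1,\infty)$.
\begin{enumerate}[label=(\roman*)]
\item For $\cL$-almost every $v\in TM$ there is exactly one maximal local geodesic $\gamma_v$, defined on an open interval around $0$, with $\dot\gamma_v(0)=v$.
\item For each $t$ the vector $\Phi_t(v)=\dot\gamma_v(t)$ exists for almost every $v$ for which $\gamma_v(t)$ is defined. The maps $\Phi_t$ form a local flow which preserves $\cL$. They are almost everywhere approximately differentiable and symplectic.
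\item If $\m=\cH^N$, then for almost every $v$ the curve $\gamma_v$ can end in finite time only at the boundary of $M$. If there is no boundary, the flow is defined for all times.
\end{enumerate}
\end{thm*}

Write $\exp_x(v)=\gamma_v(1)$. The next theorem says that the flow accounts for the geodesic between almost any two points. It also describes the measure class whose uniqueness was proved in \cite{Kel17}.

\begin{thm*}[Measure rigidity, see Theorem \ref{thm:rigidity}]
For $\m$-almost every $x$ there is a set $\cU_x\subset T_xM$ of velocities of minimizing geodesics which $\exp_x$ maps bijectively onto a set of full $\m$-measure. A subset of $\cU_x$ is Lebesgue null if and only if its image is $\m$-null.
\end{thm*}

Triangle comparison is replaced by the following four steps:
\begin{itemize}[label=--]
\item quadratic polynomials in harmonic coordinates are almost everywhere touched by squared distance functions, which produces geodesics with prescribed velocity (Proposition \ref{prop:good});
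\item among geodesics from a fixed point which extend beyond both ends by a definite amount, the initial velocity is a Lipschitz function of the endpoint (Lemma \ref{lem:lipschitz});
\item piecewise, $d^2/2$ is the restriction of a $C^{1,1}$-function of \emph{both} variables, and this function generates the flow (Proposition \ref{prop:whitney});
\item its mixed Hessian is invertible, since otherwise a rapidly oscillating potential would compress too much mass (Theorem \ref{thm:rigidity}).
\end{itemize}
Several tools come from earlier work. The contact set estimate behind the first and last steps goes back to Cabr\'e \cite{Cab97}, and a version for $\RCD$ spaces is due to Gigli \cite{Gig23}. Averaged bounds on excess functions were introduced by Colding--Naber \cite{CN12}, and the regularization of barriers by an obstacle problem is from Gigli--Mosconi \cite{GM15}. Once (i) and (ii) are known, (iii) follows from \cite{BMS23} by the counting argument of \cite{KLP21}.

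The contact set estimate also prolongs optimal transports beyond their endpoints. Combined with the interior regularity proved by Bru\`e--Semola \cite{BS20}, it extends the Jacobian equation of Cordero-Erausquelin--McCann--Schmuckenschl\"ager \cite{CMS01} to the non-smooth setting.

\begin{thm*}[see Theorem \ref{thm:maps}]
On an $\RCD(K,N)$-space the optimal map between two absolutely continuous measures is almost everywhere approximately differentiable and satisfies the Jacobian equation.
\end{thm*}

The proofs use the linearity of the Laplacian and do not cover all the spaces considered in \cite{Kel17}. We give no criterion for completeness of the flow on collapsed spaces. Uniqueness in (i) is asserted only among curves defined on both sides of time $0$.

\section{Preliminaries}\label{sec:prelim}

Throughout, $(M,d,\m)$ is an $\RCD(K,N)$-space with $N\in(1,\infty)$, full support and more than one point. Decreasing $K$ if necessary, we assume $K\le0$. The space is proper, geodesic and uniformly locally doubling, and it supports a local $(1,1)$-Poincar\'e inequality \cite{Raj12}. We write
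\[
d_x=d(x,\cdot),\qquad c(x,y)=\tfrac12d(x,y)^2,\qquad c_y=c(\cdot,y).
\]
Constants $C$ may change from line to line. Sets defined below by the existence of a geodesic with Borel properties are analytic, so Fubini's theorem applies to them.

\subsection*{Geodesics}

A \emph{geodesic} is a minimizing curve of constant speed on an interval. A \emph{local geodesic} is a curve which is a geodesic near each time. We use three known facts.
\begin{enumerate}[label=(G\arabic*)]
\item Two local geodesics which agree on a non-trivial interval agree on their common domain \cite{Den25}.
\item If $s$ and $t$ are interior times of a geodesic $\sigma$, then
\[
\liminf_{r\to0}\frac{\m(B_r(\sigma_t))}{\m(B_r(\sigma_s))}>0.
\]
This is the volume comparison along geodesics of \cite{CN12}, proved for $\RCD$ spaces in \cite{Den25}.
\item If $\mu_0,\mu_1\in\mathcal P_2(M)$ and $\mu_0\ll\m$, the optimal dynamical coupling is unique and induced by a map, and $\mu_t\ll\m$ for $t<1$. For every $y$, almost every $x$ is joined to $y$ by a unique geodesic, and this geodesic extends beyond $x$. See \cite{GRS16} and \cite[Sections 5 and 6]{Kel17}.
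\end{enumerate}
If there is a unique geodesic $[0,1]\to M$ from $x$ to $z$, we denote its point at time $t$ by $y_t(x,z)$. Null sets of $M\times M$ refer to $\m\otimes\m$.

\begin{lem}\label{lem:null}
\begin{enumerate}[label=(\roman*)]
\item If $S\subset M\times M$ is null and $t\in(0,1)$, then for almost every $(x,z)$ neither $(x,y_t(x,z))$ nor $(y_t(x,z),z)$ lies in $S$.
\item If $W\subset M\times M$ has full measure, then almost every pair has the form $(x,y_t(x,z))$ with $(x,z)\in W$ and rational $t\in(0,1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from (G3), applied to Dirac targets, and Fubini's theorem.

For (ii) we may assume that pairs in $W$ have unique geodesics. Fix $x$ such that the slice $W_x$ has full measure, and fix a rational $\delta>0$. Let $A$ be the set of points $y=\sigma_1$, where $\sigma:[0,1+2\delta]\to M$ is a geodesic from $x$. By (G1), $y$ determines $\sigma$. Restrictions of geodesics from a common point form an optimal coupling. Hence by (G3) the map $\sigma_1\mapsto\sigma_{1+\delta}$ pushes $\m|_A$ to an absolutely continuous measure, and $\sigma_{1+\delta}\in W_x$ for almost every $y\in A$. As $\delta$ varies, the sets $A$ cover almost all of $M$.
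\end{proof}

Let $\cE$ be the set of geodesics defined on an open interval containing $[0,1]$. Applying (ii) to the pairs $(x,z)$ whose geodesic extends beyond $x$, we see that almost every pair equals $(\sigma_0,\sigma_1)$ for some $\sigma\in\cE$.

\subsection*{Laplacian estimates}

Inequalities such as $\Delta u\le\Lambda$ are meant weakly. Let $\cD$ be the algebra of compactly supported Lipschitz functions with bounded Laplacian. It contains cut-off functions for concentric balls, with bounds depending only on $K$, $N$ and the radii \cite{MN19}.
\begin{enumerate}[label=(L\arabic*)]
\item One has $\Delta c_y\le C(K,N,R)$ on $B_R(y)$ \cite{Gig15}. A common upper bound on the Laplacian passes to the infimum of an equi-Lipschitz family that is bounded below.
\item If $u\ge0$ is Lipschitz with $\Delta u\le\Lambda$ on $B_4(x)$, where $\Lambda\ge0$, and $u(x)=0$, then
\[
\fint_{B_r(x)}u\,d\m\le C(K,N)\Lambda r^2\qquad\text{for }r\le1.
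\]
This is the weak Harnack inequality; see also \cite[Section 3]{MN19}.
\item If $r\le1$ and $|\Delta u|\le\Lambda$ on $B_{2r}(x)$, then the slope of $u$ on $B_r(x)$ is at most
\[
C(K,N)\Big(\frac1r\fint_{B_{2r}(x)}|u|\,d\m+\Lambda r\Big),
\]
see \cite{Jia14}.
\item Each $u\in\cD$ has a Hessian in $L^2$, depending linearly on $u$, and $|\nabla u|\in W^{1,2}$ with $|\nabla|\nabla u||\le|\Hess u|$ \cite{Gig18,DGP21}.
\end{enumerate}

\subsection*{Tangent vectors and the Liouville measure}

We recall the structure theory \cite{MN19,KM18,GP21,BS20}, using the harmonic charts of \cite{BPS21}, multiplied by cut-off functions, and Cheeger's differentiation theorem \cite{Che99}. There are an integer $n\ge1$, countably many disjoint compact sets $U_i$ whose union $M^*$ has full measure, and maps $\pi_i\in\cD^n$ with the following properties. For $x\in U_i$ we write $\pi=\pi_i$.
\begin{enumerate}[label=(C\arabic*)]
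\item The map $\pi|_{U_i}$ is bi-Lipschitz. It pushes $\m|_{U_i}$ to a measure whose Lebesgue density on $\pi(U_i)$ lies between two positive constants. The gradients $\nabla\pi^1,\dots,\nabla\pi^n$ form a basis almost everywhere on $U_i$.
\item There are scalar products $\langle\cdot,\cdot\rangle_x$ on $\R^n$, continuous in $x\in U_i$, such that
\[
|\pi(y)-\pi(z)|_x=d(y,z)+o\big(d(x,y)+d(x,z)\big)\qquad\text{as }y,z\to x\text{ in }M.
\]
\item Put $\vol=\cH^n|_{M^*}$ and let $\cL_x$ be the Lebesgue measure of $|\cdot|_x$. Then $\m=\theta\vol$ with $0<\theta<\infty$. As $r\to0$, the image of $r^{-n}\m|_{B_r(x)}$ under $(\pi-\pi(x))/r$ converges weakly to $\theta(x)\cL_x$ on the unit ball.
\end{enumerate}
We set $T_xM=(\R^n,\langle\cdot,\cdot\rangle_x)$, $TM=\bigsqcup_{x\in M^*}T_xM$ and
\[
\cL=\int\cL_x\,d\vol(x).
\]
In the \emph{cotangent coordinates} $\xi=\pi(x)$ and $a=\langle v,\cdot\rangle_x$, the measure $\cL$ is $d\xi\,da$. For $v\in T_xM$ put
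\[
\ell_v(z)=\langle v,\pi(z)-\pi(x)\rangle_x.
\]
By (C2) and (C3), both the ascending and the descending slope of $\ell_v$ at $x$ equal $|v|_x$.

A curve $\sigma$ with $\sigma_t=x\in M^*$ has \emph{velocity} $\dot\sigma_t=(\pi\circ\sigma)'(t)$ if this derivative exists. Another choice of charts changes $T_xM$ by a linear isometry at almost every point, so these notions are intrinsic up to null sets.

A map is \emph{Lusin--Lipschitz} if, up to a null set, its domain is a countable union of Borel sets on which it is Lipschitz. On $TM$ this is understood in cotangent coordinates. Read in charts, such a map is approximately differentiable almost everywhere.

The next two lemmas are proved in the appendix.

\begin{lem}\label{lem:obstacle}
Let $f\le g$ be $L$-Lipschitz functions on $B_{R+2}(o)$, bounded by $L$, with $\Delta f\ge-L$ and $\Delta g\le L$. Then there is $\psi\in\cD$ with $f\le\psi\le g$ on $B_R(o)$ and $|\Delta\psi|\le C(K,N,R,L)$.
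\end{lem}

\begin{lem}\label{lem:taylor}
Let $\psi\in\cD$. For almost every $x$ there are $v\in T_xM$ and $C$ such that $|\psi-\psi(x)-\ell_v|\le Cd_x^2$.
\end{lem}

\subsection*{Barriers}

For $s,t>0$ one has
\begin{equation}\label{eq:triangle}
\frac{c(p,z)}s+\frac{c(z,q)}t\ge\frac{c(p,q)}{s+t},
\end{equation}
with equality exactly when $z$ divides a geodesic from $p$ to $q$ in the ratio $s:t$. For a geodesic $\sigma$ with $\sigma_0=x$ and a time $t\ne0$ in its domain, define
\[
b^t_\sigma(z)=\frac{c(x,\sigma_t)-c(z,\sigma_t)}t.
\]
These functions vanish at $x$. Whenever they are defined, \eqref{eq:triangle} gives
\begin{equation}\label{eq:order}
b_\sigma^s\le b_\sigma^t\le b_\sigma^{-t}\le b_\sigma^{-s}\qquad\text{for }0<s<t.
\end{equation}
The equality case of \eqref{eq:triangle} gives a \emph{gluing criterion}: if $\sigma:[-s,0]\to M$ and $\eta:[0,t]\to M$ are geodesics with $\sigma_0=\eta_0$ and $b_\eta^t\le b_\sigma^{-s}$ on $M$, then their concatenation is a geodesic.

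\begin{lem}\label{lem:velocity}
Let $\sigma$ be a geodesic with $\sigma_0=x\in M^*$, let $v\in T_xM$ and let $t>0$.
\begin{enumerate}[label=(\roman*)]
\item If $b_\sigma^t\le\ell_v+o(d_x)$, then $\sigma$ has right velocity $v$ at $0$.
\item If $\sigma$ is defined on $[-t,t]$ and has right velocity $v$ at $0$, then $\dot\sigma_0=v$ and $b_\sigma^{\pm t}=\ell_v+o(d_x)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\lambda$ be the speed of $\sigma$ and put $v_s=(\pi(\sigma_s)-\pi(x))/s$. By (C2), $|v_s|_x\to\lambda$.

(i) Since $b_\sigma^t\ge-\lambda d_x-o(d_x)$, we have $|v|_x\le\lambda$. Since $b_\sigma^t(\sigma_s)=\lambda^2s+O(s^2)$, we have $\langle v,v_s\rangle_x\ge\lambda^2-o(1)$ as $s\downarrow0$. Hence $|v_s-v|_x\to0$.

(ii) By (C2), $|v_s+v_{-s}|_x\to2\lambda$, so $v_{-s}\to v$. Fix $A>0$ and put $r=d(x,z)$. Then (C2) gives
\[
b_\sigma^{\pm Ar}(z)=\frac{|Arv|_x^2-|\pi(z)-\pi(x)\mp Arv|_x^2+o(r^2)}{\pm2Ar}
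=\ell_v(z)\mp\frac r{2A}+o(r).
\]
Now use \eqref{eq:order} and let $A\to\infty$.
\end{proof}

\section{Existence of geodesics with prescribed velocity}

In this section we produce geodesics by touching a function from below. For completeness we derive the contact set estimate from the evolution variational inequality; compare \cite{Gig23}.

\begin{lem}[Contact sets]\label{lem:abp}
Let $f$ be $L$-Lipschitz and constant outside a compact set, with $\Delta f\le\Lambda$. Let $t>0$ and let $A,Y\subset M$ be compact. If $f+c_y/t$ attains its minimum over $M$ at a point of $A$ for every $y\in Y$, then
\[
\m(A)\ge e^{-t\Lambda-2|K|t^2L^2}\,\m(Y).
\]
\end{lem}

\begin{proof}
Assume $\m(Y)>0$ and choose a Borel selection $F:Y\to A$ of minimum points. Comparing $F(y)$ with $y$ gives $d(F(y),y)\le2tL$. Put $\nu=\m|_Y/\m(Y)$ and $\mu=F_*\nu$. For all $z\in M$ and $y\in Y$,
\[
c(z,y)\ge c(F(y),y)+tf(F(y))-tf(z).
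\]
Let $\mu_s$ be the heat flow of $\mu$ and let $P_s$ be the heat semigroup. Integrating against an optimal coupling of $\mu_s$ and $\nu$, we obtain
\[
\tfrac12W_2^2(\mu_s,\nu)-\tfrac12W_2^2(\mu,\nu)\ge-t\int(P_sf-f)\,d\mu\ge-t\Lambda s.
\]
By \cite{AGS14,AGMR15}, for almost every $s>0$,
\[
\frac d{ds}\frac12W_2^2(\mu_s,\nu)+\frac K2W_2^2(\mu_s,\nu)+\Ent_\m(\mu_s)\le\Ent_\m(\nu).
\]
Average this over $[0,s]$ and let $s\to0$. Lower semicontinuity of the entropy yields
\[
-\log\m(A)\le\Ent_\m(\mu)\le-\log\m(Y)+t\Lambda+2|K|t^2L^2.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:touch}
Let $f$ be as in the lemma. For almost every $x$ there are a rational $t>0$ and $y\in M$ such that $f+c_y/t$ is minimal at $x$.
\end{cor}

\begin{proof}
For fixed $t$ the set $A_t$ of such points is closed. Apply the lemma to $Y=\bar B_R(o)$ and $A=A_t\cap\bar B_{R+2tL}(o)$. It follows that $\m(\bar B_R(o)\setminus A_t)\to0$ as $t\to0$.
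\end{proof}

\begin{defn}[good vector]
A vector $v\in T_xM$ is \emph{good} if for every $C>0$ there are $t>0$ and a geodesic $\eta:[0,t]\to M$ from $x$ with
\[
b_\eta^t\le\ell_v-Cd_x^2\qquad\text{on }M.
\]
\end{defn}

The freedom to choose $C$ large will be the source of uniqueness.

\begin{prop}\label{prop:good}
Almost every vector is good. If $v$ and $-v$ are good, there is a geodesic $\sigma$ defined near $0$ with $\dot\sigma_0=v$.
\end{prop}

\begin{proof}
Fix a chart $(U_i,\pi)$ and $k\in\mathbb N$. For $a\in\R^n$ consider $f=a\cdot\pi-k|\pi|^2\in\cD$, where we use the standard scalar product. Then
\[
f-f(x)=(a-2k\pi(x))\cdot(\pi-\pi(x))-k|\pi-\pi(x)|^2.
\]
Apply Corollary \ref{cor:touch} for each $a$ and use Fubini's theorem. For almost every $v\in T_xM$ with $x\in U_i$, and for every $k$, we find $t>0$ and a geodesic $\eta$ from $x$ with
\[
b_\eta^t\le\ell_v-k|\pi-\pi(x)|^2.
\]
Given $C$, by (C2) we can choose $k$ so that the right-hand side is at most $\ell_v-Cd_x^2$ on some ball $B_\rho(x)$. By \eqref{eq:order} the inequality on this ball persists when $t$ is decreased. If $\lambda$ is the speed of $\eta$, the triangle inequality gives $b_\eta^t\le\lambda d_x-d_x^2/(2t)$. For small $t$ this is at most $\ell_v-Cd_x^2$ outside $B_\rho(x)$. Thus $v$ is good.

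If $\eta$ and $\eta'$ are such geodesics for $v$ and $-v$, then $b_\eta^t\le\ell_v\le-b_{\eta'}^{t'}$. By the gluing criterion, the reverse of $\eta'$ followed by $\eta$ is a geodesic. Its velocity at $0$ is $v$ by Lemma \ref{lem:velocity}.
\end{proof}

\section{Regular pairs and uniqueness}

\subsection*{Regular pairs}

\begin{defn}[regular pair]
A pair $(x,y)$ is \emph{regular at $x$} if $x\in M^*$ and there are $v\in T_xM$ and $C$ with
\begin{equation}\label{eq:regular}
c_y\ge c_y(x)-\ell_v-Cd_x^2\qquad\text{on }M.
\end{equation}
By Lemma \ref{lem:velocity}, every geodesic $[0,1]\to M$ from $x$ to $y$ then has initial velocity $v$, and we write $v=\log_xy$. Let $\cR$ be the set of pairs $(\sigma_0,\sigma_1)$ with $\sigma\in\cE$ which are regular at both points.
\end{defn}

\begin{lem}\label{lem:regular}
The set $\cR$ has full measure in $M\times M$.
\end{lem}

\begin{proof}
By symmetry and the remark after Lemma \ref{lem:null}, it suffices to fix $y$ and prove \eqref{eq:regular} for almost every $x$. Fix $\delta,R>0$. Let $G$ be the set of $x\in\bar B_R(y)$ for which there is a geodesic $\sigma:[-\delta,1]\to M$ with $\sigma_0=x$ and $\sigma_1=y$. By (G3), countably many such sets cover almost all of $M$. Define
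\[
g(z)=\min\Big\{\frac{c(w,z)}\delta-\frac{c(w,y)}{1+\delta}\ \Big|\ w\in\bar B_{(1+\delta)R}(y)\Big\}.
\]
By \eqref{eq:triangle} we have $-c_y\le g$, with equality on $G$. By (L1) and Lemma \ref{lem:obstacle} there is $\psi\in\cD$ with $-c_y\le\psi\le g$ near $G$. At almost every $x\in G$, Lemma \ref{lem:taylor} gives
\[
-c_y\le\psi\le-c_y(x)+\ell_v+Cd_x^2
\]
near $x$. Enlarging $C$ gives \eqref{eq:regular} on all of $M$.
\end{proof}

\subsection*{Dependence of the velocity on the endpoint}

We must show that the pairs outside $\cR$ account only for a null set of velocities. This needs an estimate valid for all extendable geodesics.

For $k\ge3$ let $\cE_k$ be the set of geodesics on $[-\delta,1+\delta]$, where $\delta=1/k$, of speed at most $k$. Let $\sigma\in\cE_k$, $x=\sigma_0$, $y=\sigma_1$ and $\tau_s=\sigma_{1+s}$. Put
\[
\alpha=b_\sigma^\delta,\qquad e_0=b_\sigma^{-\delta}-b_\sigma^\delta,\qquad
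\beta=b_\tau^\delta,\qquad e_1=b_\tau^{-\delta}-b_\tau^\delta.
\]
The excess functions $e_0$ and $e_1$ are non-negative and vanish at $x$ and $y$, respectively. By (L1) and (L2),
\begin{equation}\label{eq:excess}
\fint_{B_r(x)}e_0\,d\m+\fint_{B_r(y)}e_1\,d\m\le C(K,N,k)r^2\qquad\text{for }r\le1.
\end{equation}
Apply \eqref{eq:triangle} along the chain $\sigma_{-\delta},z,w,\sigma_{1+\delta}$, and then along the chain $z,\sigma_\delta,\sigma_{1-\delta},w$. This gives the two inequalities
\begin{equation}\label{eq:split}
-e_0(z)\le c(z,w)-c(x,y)+\alpha(z)-\beta(w)\le e_1(w)\qquad\text{for all }z,w\in M.
\end{equation}
Comparing with the cases $z=x$ and $w=y$, we get
\begin{equation}\label{eq:cross}
|c(z,w)-c(z,y)-c(x,w)+c(x,y)|\le e_0(z)+e_1(w).
\end{equation}

\begin{lem}\label{lem:lipschitz}
Let $\sigma,\sigma'\in\cE_k$ satisfy $\sigma_0=\sigma_0'=x\in M^*$ and have velocities $v,v'$ at $0$. Then
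\[
|v-v'|_x\le C(K,N,k)\,d(\sigma_1,\sigma_1').
\]
\end{lem}

\begin{proof}
Since $|v-v'|_x\le2k$, it suffices to prove $|v-v'|_x\le Cr$ whenever $d(\sigma_1,\sigma_1')<r\le\frac12$. We mark the objects attached to $\sigma'$ with a prime.

Lemma \ref{lem:obstacle} gives $\psi,\psi'\in\cD$, with Laplacians bounded by $C(K,N,k)$, such that
\[
\alpha\le\psi\le\alpha+e_0,\qquad\alpha'\le\psi'\le\alpha'+e_0'\qquad\text{on }B_1(x).
\]
By Lemma \ref{lem:velocity}, $\psi-\psi'=\ell_{v-v'}+o(d_x)$. Hence the slope of $\psi-\psi'$ at $x$ equals $|v-v'|_x$.

By \eqref{eq:excess} and doubling there is $w\in B_r(\sigma_1)$ with $e_1(w)+e_1'(w)\le Cr^2$. Write \eqref{eq:split} for $\sigma$ and $\sigma'$ with this same $w$ and subtract. The term $c(z,w)$ cancels, so for some constant $A$,
\[
|\psi-\psi'-A|\le2e_0+2e_0'+Cr^2\qquad\text{on }B_{2r}(x).
\]
By \eqref{eq:excess} the mean of the right-hand side over $B_{2r}(x)$ is at most $Cr^2$. Now (L3) bounds the slope of $\psi-\psi'$ at $x$ by $Cr$.
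\end{proof}

\begin{cor}\label{cor:null}
If $S\subset M\times M$ is null, then the velocities $\dot\sigma_0$ of the geodesics $\sigma\in\cE$ with $(\sigma_0,\sigma_1)\in S$ form an $\cL$-null set.
\end{cor}

\begin{proof}
We may take $S$ Borel. Fix $x\in M^*$ such that the slice $S_x$ is null. By (C3) and (G2), if $\sigma\in\cE$ and $\sigma_0=x$, then $\sigma_1$ belongs to
\[
P=\{y\mid\liminf_{r\to0}r^{-n}\m(B_r(y))>0\}.
\]
The usual covering argument gives $\cH^n|_P\ll\m$, so $\cH^n(S_x\cap P)=0$. By Lemma \ref{lem:lipschitz}, the velocities in question at $x$ are covered by countably many Lipschitz images of subsets of $S_x\cap P$. They are therefore $\cL_x$-null, and Fubini's theorem concludes the proof.
\end{proof}

\begin{rem*}
The set $P$ is needed because on a collapsed space an $\m$-null set can have Hausdorff dimension larger than $n$ \cite{PW22}.
\end{rem*}

\subsection*{Uniqueness}

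Call $v\in TM$ \emph{generic} if for every rational $t\ne0$ the vector $tv$ is good, and every $\sigma\in\cE$ with $\dot\sigma_0=tv$ satisfies $(\sigma_0,\sigma_1)\in\cR$. By Proposition \ref{prop:good}, Lemma \ref{lem:regular} and Corollary \ref{cor:null}, almost every vector is generic.

\begin{thm}\label{thm:unique}
For every generic $v$ there is exactly one maximal local geodesic $\gamma_v:I(v)\to M$, with $I(v)$ an open interval containing $0$, such that $\dot\gamma_v(0)=v$.
\end{thm}

\begin{proof}
Proposition \ref{prop:good} gives existence near $0$. It remains to show that two local geodesics $\sigma,\sigma'$, defined near $0$ with velocity $v\in T_xM$, agree on their common domain.

For small rational $t>0$ the curves $s\mapsto\sigma_{-ts}$ and $s\mapsto\sigma'_{-ts}$ restrict to elements of $\cE$ with velocity $-tv$. Hence the pairs $(x,\sigma_{-t})$ and $(x,\sigma'_{-t})$ are regular at $x$. By \eqref{eq:regular} there is $C$ with
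\[
\min\{b_\sigma^{-t},b_{\sigma'}^{-t}\}\ge\ell_v-Cd_x^2.
\]
Since $v$ is good, there is a geodesic $\eta:[0,s]\to M$ from $x$ with $b_\eta^s\le\ell_v-Cd_x^2$. By the gluing criterion, $\eta$ prolongs both $\sigma|_{[-t,0]}$ and $\sigma'|_{[-t,0]}$. By (G1), $\sigma$ and $\sigma'$ agree on $[-t,0]$, and hence on their common domain.
\end{proof}

We write $\Phi_t(v)=\dot\gamma_v(t)$ whenever this velocity exists. Let $\cU$ be the set of generic $v$ such that $\gamma_v$ is minimizing on an open interval containing $[0,1]$, and put $\cU_x=\cU\cap T_xM$. For $v\in\cU_x$ and $y=\exp_xv:=\gamma_v(1)$ we have
\begin{equation}\label{eq:log}
(x,y)\in\cR,\qquad v=\log_xy,\qquad\Phi_1(v)=-\log_yx.
\end{equation}

\section{Invariance of the Liouville measure}

In classical mechanics the action is a generating function of the flow, and Liouville's theorem follows from the symmetry of its mixed derivatives. The next proposition makes this argument available.

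\begin{prop}[Generating function]\label{prop:whitney}
Up to a null set, $\cR$ is a countable disjoint union of compact sets $Q\subset U_i\times U_j$ with the following property. There is $H\in C^{1,1}(\R^n\times\R^n)$ such that for $(x,y)\in Q$, $\xi=\pi_i(x)$ and $\eta=\pi_j(y)$,
\[
H(\xi,\eta)=c(x,y),\qquad
\partial_\xi H(\xi,\eta)=-\langle\log_xy,\cdot\rangle_x,\qquad
\partial_\eta H(\xi,\eta)=-\langle\log_yx,\cdot\rangle_y.
\]
\end{prop}

\begin{proof}
Let $p=(x,y)\in\cR\cap(U_i\times U_j)$. Let $A_p$ be the affine function on $\R^{2n}$ which has the value and derivative prescribed in the statement at $(\pi_i(x),\pi_j(y))$.

With $v=\log_xy$, the function $c_y-c_y(x)+\ell_v+Cd_x^2$ is non-negative by \eqref{eq:regular} and vanishes at $x$. Its Laplacian is bounded above on $B_4(x)$. By (L2),
\[
\fint_{B_r(x)}|c_y-c_y(x)+\ell_v|\,d\m\le C_pr^2\qquad\text{for }r\le1.
\]
The same holds with $x$ and $y$ exchanged. Adding \eqref{eq:cross} and using \eqref{eq:excess}, we obtain
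\begin{equation}\label{eq:average}
\fint_{B_r(x)\times B_r(y)}\big|c(z,w)-A_p(\pi_i(z),\pi_j(w))\big|\,d\m(z)\,d\m(w)\le C_pr^2.
\end{equation}
If $x$ and $y$ are density points of $U_i$ and $U_j$, then after enlarging $C_p$ we also have
\[
C_p^{-1}r^n\le\m(U_i\cap B_r(x))\le\m(B_r(x))\le C_pr^n\qquad\text{for }r\le1,
\]
and likewise at $y$. Exhaust almost all of $\cR$ by disjoint compact sets $Q\subset U_i\times U_j$ on each of which one constant works for all $p$.

Let $p=(x,y)$ and $p'=(x',y')$ be distinct points of $Q$ with
\[
r=\max\{d(x,x'),d(y,y')\}\le\tfrac12.
\]
By (C1), the set $E=\pi_i(U_i\cap B_r(x))\times\pi_j(U_j\cap B_r(y))$ has Lebesgue measure at least $r^{2n}/C$. It lies in a ball $B$ of radius $Cr$ which contains the coordinates of $p$ and $p'$. Using \eqref{eq:average} for $p$ at radius $r$ and for $p'$ at radius $2r$, we get
\[
\fint_E|A_p-A_{p'}|\le Cr^2.
\]
The supremum of the modulus of an affine function on a ball is controlled by its mean on any subset occupying a fixed fraction of the ball. Therefore
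\[
\sup_B|A_p-A_{p'}|\le Cr^2,\qquad|\nabla A_p-\nabla A_{p'}|\le Cr.
\]
For $r>\frac12$ such bounds hold because the coefficients of $A_p$ are bounded on $Q$. Since the charts are bi-Lipschitz, these are the hypotheses of Whitney's $C^{1,1}$ extension theorem \cite[Chapter VI]{Ste70}, which provides $H$.
\end{proof}

Define $\Psi_0,\Psi_1:\cR\to TM$ by $\Psi_0(x,y)=\log_xy$ and $\Psi_1(x,y)=\log_yx$.

\begin{lem}\label{lem:symmetry}
For every measurable $A\subset\cR$ one has $\cL(\Psi_0(A))=\cL(\Psi_1(A))$. If $A$ is contained in a piece $Q$, the common value is
\begin{equation}\label{eq:det}
\int_{(\pi_i\times\pi_j)(A)}|\det\partial_\xi\partial_\eta H|\,d\xi\,d\eta.
\end{equation}
\end{lem}

\begin{proof}
In cotangent coordinates the restrictions of $\Psi_0$ and $\Psi_1$ to $Q$ are the Lipschitz maps
\[
(\xi,\eta)\mapsto(\xi,-\partial_\xi H),\qquad(\xi,\eta)\mapsto(\eta,-\partial_\eta H).
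\]
The Hessian of $H$ is symmetric almost everywhere, so both have Jacobian $|\det\partial_\xi\partial_\eta H|$. By Lemma \ref{lem:velocity} and Theorem \ref{thm:unique}, a generic vector has at most one preimage in $\cR$ under each of $\Psi_0$ and $\Psi_1$. The area formula now gives \eqref{eq:det}.

For the same reason the images of distinct pieces overlap only in null sets. By Corollary \ref{cor:null}, the part of $\cR$ outside the pieces has null images. Summing over the pieces proves the first claim.
\end{proof}

\begin{thm}[Liouville's theorem]\label{thm:liouville}
Let $D_t$ be the set of generic $v$ with $t\in I(v)$. Up to null sets, $\Phi_t$ is a bijection from $D_t$ to $D_{-t}$ which preserves $\cL$. Moreover, $\Phi_s\circ\Phi_t=\Phi_{s+t}$ almost everywhere on $D_t\cap D_{s+t}$.
\end{thm}

\begin{proof}
Let $V\subset\cU$ be measurable and let $A$ be the set of pairs $(x,\exp_xv)$ with $v\in V$. By \eqref{eq:log}, $\Psi_0(A)=V$ and $\Psi_1(A)=-\Phi_1(V)$. Lemma \ref{lem:symmetry} gives $\cL(\Phi_1(V))=\cL(V)$. For $r\ne0$ we have $\Phi_r(v)=r^{-1}\Phi_1(rv)$ almost everywhere on $r^{-1}\cU$, so $\Phi_r$ preserves $\cL$ there as well. In particular, it pulls back null sets to null sets.

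Fix $t\ne0$ and $k\in\mathbb N$, and put $r=t/k$. Let $D_t^k$ consist of those $v\in D_t$ for which $\gamma_v$ is minimizing on a neighborhood of the interval between $jr$ and $(j+1)r$ for each $0\le j<k$. By induction on $j$, for almost every $v\in D_t^k$ the vector $\Phi_{jr}(v)$ exists, is generic and lies in $r^{-1}\cU$. By Theorem \ref{thm:unique}, its geodesic is $\gamma_v(jr+\cdot)$. Thus $\Phi_t=(\Phi_r)^k$ almost everywhere on $D_t^k$, and $\Phi_t$ preserves $\cL$ there.

By compactness, the sets $D_t^{k!}$ increase to $D_t$. Hence $\Phi_t$ preserves $\cL$ on $D_t$, and $\Phi_t(v)$ is generic for almost every $v\in D_t$. Uniqueness now gives the flow property and shows that $\Phi_{-t}$ inverts $\Phi_t$.
\end{proof}

\section{Measure rigidity}

So far the mixed Hessian of $H$ could be singular on a set of positive measure. The geodesics between the corresponding pairs would then be invisible to $\cL$. In this section we exclude this.

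\begin{thm}\label{thm:rigidity}
On each piece $Q$ of Proposition \ref{prop:whitney}, the matrix $\partial_\xi\partial_\eta H$ is invertible almost everywhere. For almost every $x$ the map $\exp_x$ is injective on $\cU_x$, and the measures $(\exp_x)_*(\cL_x|_{\cU_x})$ and $\m$ are mutually absolutely continuous.
\end{thm}

\begin{cor}\label{cor:symplectic}
The maps $\Phi_t$ are Lusin--Lipschitz. In cotangent coordinates their approximate differentials preserve the standard symplectic form almost everywhere.
\end{cor}

\begin{proof}[Proof of the theorem]
The second assertion follows from the first. Injectivity is contained in \eqref{eq:log}. By \eqref{eq:det}, Lemma \ref{lem:regular} and Corollary \ref{cor:null}, the map $v\mapsto(x,\exp_xv)$ pushes $\cL|_\cU$ to a measure equivalent to $\m\otimes\m$. It remains to disintegrate over $x$.

For the first assertion, let $\cR'$ be the set of pairs $(x,y)$ in the pieces $Q$ at which $\nabla H$ is differentiable, and such that $x$ and $y$ are, in coordinates, density points of the respective slices of $Q$. This set has full measure. Let $\cR^0\subset\cR'$ be the subset where $\partial_\xi\partial_\eta H$ is singular, and suppose that it is not null.

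By Lemma \ref{lem:null} and Fubini's theorem there are a rational $t\in(0,1)$, a point $z$, pieces $Q\subset U_i\times U_j$ and $Q'\subset U_j\times U_l$, and a compact set $G\subset U_i$ of positive measure with the following property. Each $x\in G$ is joined to $z$ by a unique geodesic, and $T(x)=y_t(x,z)$ satisfies
\[
(x,T(x))\in Q\cap\cR^0,\qquad(T(x),z)\in Q'\cap\cR'.
\]
Uniqueness of the geodesics makes $T$ continuous on $G$. Let $H,H'$ be the functions of $Q,Q'$, and put
\[
F(\xi,\eta)=\frac{H(\xi,\eta)}t+\frac{H'(\eta,\pi_l(z))}{1-t}.
\]
The left and right velocities of the geodesic at $T(x)$ agree by Lemma \ref{lem:velocity}. Hence
\begin{equation}\label{eq:critical}
\partial_\eta F\big(\pi_i(x),\pi_j(T(x))\big)=0\qquad\text{for all }x\in G.
\end{equation}
Let $B(x)$ be the symmetric matrix $\partial_\eta^2F$ at this point.

\smallskip
\textsc{Step 1}: \emph{$B(x)$ is invertible for almost every $x\in G$.}

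Suppose that $B$ is singular on a compact set $G'\subset G$ of positive measure. For $x\in G'$ the function
\[
u_x=\frac{c_x}t+\frac{c_z}{1-t}-c(x,z)
\]
is non-negative and proper, and it vanishes only at $T(x)$.

Let $\epsilon>0$ be small. Let $Z_\epsilon\subset\R^n$ be the set of points having a coordinate at distance at most $\epsilon$ from an integer. Choose a smooth $\mathbb Z^n$-periodic $\chi:\R^n\to[0,1]$ with $\chi=0$ on $Z_\epsilon$ and $\chi=1$ outside $Z_{2\epsilon}$. Fix $R>1+\max_Gc_z$ and define, for $r\le1$,
\[
f_r=\min\Big\{\frac{c_z}{1-t},R\Big\}+\kappa r^2\chi(\pi_j/r).
\]
By the chain rule we can choose $\kappa=\kappa(\epsilon)>0$ so small that the Lipschitz constant and the Laplacian of the last term are bounded by $1$ for all $r\le1$. Lemma \ref{lem:abp} then applies to $f_r$ with constants independent of $\epsilon$ and $r$.

Fix $x\in G'$ and put $\eta=\pi_j(T(x))$. Choose $e\in\ker B(x)$ with $|e|_\infty=1$. For each $r$ there is $s\in[0,1]$ such that $\eta+sre$ has a coordinate in $r\mathbb Z$. By the density condition in the definition of $\cR'$, there are points $w_r$ with
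\[
(x,w_r)\in Q,\qquad(w_r,z)\in Q',\qquad\pi_j(w_r)=\eta+sre+o(r).
\]
For small $r$ we have $\chi(\pi_j(w_r)/r)=0$. Taylor's formula for $F$ and \eqref{eq:critical} give $u_x(w_r)=o(r^2)$. Consequently
\[
\min_M\,(f_r+c_x/t)\le c(x,z)+o(r^2).
\]
It follows that the minimum points $w$ satisfy $u_x(w)+\kappa r^2\chi(\pi_j(w)/r)=o(r^2)$. Hence they converge to $T(x)$, and $\pi_j(w)\in rZ_{2\epsilon}$ for small $r$.

Choose a compact neighborhood $O$ of $T(G')$ with $\m(O\setminus T(G'))\le\epsilon$, and put $A_r=O\cap\pi_j^{-1}(rZ_{2\epsilon})$. Since $T(G')\subset U_j$, property (C1) gives $\m(A_r)\le C\epsilon$. Let $Y_r$ be the compact set of $x\in G'$ for which $f_r+c_x/t$ has a minimum point in $A_r$. We have shown that each $x\in G'$ lies in $Y_r$ for all small $r$. By Fatou's lemma and Lemma \ref{lem:abp},
\[
\m(G')\le\liminf_{r\to0}\m(Y_r)\le C\epsilon,
\]
with $C$ independent of $\epsilon$. This is a contradiction.

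\smallskip
\textsc{Step 2}: \emph{Conclusion.}

After shrinking $G$ we may assume that $B$ is invertible on $G$. Let $x'\to x$ within $G$, and let $\delta\xi,\delta\eta$ be the increments of $\pi_i$ and $\pi_j\circ T$. By \eqref{eq:critical} and the continuity of $T$,
\[
\tfrac1t(\partial_\xi\partial_\eta H)\,\delta\xi+B(x)\,\delta\eta=o(|\delta\xi|+|\delta\eta|).
\]
Thus in coordinates $T$ is differentiable relative to $G$, with derivative $-t^{-1}B^{-1}\partial_\xi\partial_\eta H$. This matrix is singular at every point of $G$. The area formula and (C1) give $\m(T(G))=0$. But $T_*(\m|_G)\ll\m$ by (G3), a contradiction.
\end{proof}

\begin{proof}[Proof of the corollary]
On a piece $Q$ the Lipschitz map $\Psi_0$ has an invertible derivative almost everywhere. After a further countable decomposition, and up to null sets, it is therefore bi-Lipschitz. So $\Phi_1=-\Psi_1\circ\Psi_0^{-1}$ is Lusin--Lipschitz on $\cU$. It has the form
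\[
(\xi,-\partial_\xi H)\mapsto(\eta,\partial_\eta H),
\]
and its differential is symplectic because the Hessian of $H$ is symmetric. Both properties are preserved by the rescaling and composition used in the proof of Theorem \ref{thm:liouville}.
\end{proof}

\begin{rem*}
By \cite{Kel17}, two finite-dimensional $\RCD$ measures of full support on $(M,d)$ have the same null sets. Hence $\cL$ and the flow depend only on the metric.
\end{rem*}

\section{Infinite geodesics on non-collapsed spaces}

In this section $\m=\cH^N$, so that $n=N$ and $\theta=1$ almost everywhere \cite{DPG18}. The boundary $\partial M$ is the closure of the set of points having a Euclidean half-space as a tangent cone. Let $\omega_N$ be the volume of the Euclidean unit ball. Bru\`e--Mondino--Semola \cite{BMS23} proved that for every compact $Z\subset M\setminus\partial M$,
\begin{equation}\label{eq:bms}
\int_Z\Big|1-\frac{\m(B_r(x))}{\omega_Nr^N}\Big|\,d\m(x)=o(r)\qquad\text{as }r\to0.
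\end{equation}

\begin{thm}\label{thm:complete}
For almost every $v$, the limit of $\gamma_v$ at any finite endpoint of $I(v)$ lies in $\partial M$. In particular, if $\partial M=\varnothing$, then $I(v)=\R$ for almost every $v$.
\end{thm}

\begin{proof}
Let $r\le1$. By the measure contraction property, the map $y\mapsto y_t(x,y)$ pushes $\m|_{B_r(x)}$ to a measure bounded by $(1+Cr^2)t^{-N}\m|_{B_{tr}(x)}$. Compose with $(\pi-\pi(x))/t$ and let $t\to0$. For almost every $x$, Lemma \ref{lem:regular} and (C3) give
\[
(\log_x)_*(\m|_{B_r(x)})\le(1+Cr^2)\cL_x.
\]
By Theorem \ref{thm:rigidity} the measure on the left is concentrated on $\cU_x\cap\{|v|<r\}$.

Let $Z\subset M\setminus\partial M$ be compact. Let $W_r$ be the set of vectors $w$ based in $Z$ with $|w|<1$ and $rw\notin\cU$. The preceding bound and \eqref{eq:bms} yield
\[
\cL(W_r)\le\int_Z\Big(\omega_N-\frac{\m(B_r(x))}{(1+Cr^2)r^N}\Big)d\m(x)=o(r).
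\]

Fix $T>0$. Let $V$ be the set of generic $v$ with $|v|<1$ and $\sup I(v)\le T$ such that $\gamma_v$ stays in $Z$ at non-negative times. Put $r=T/k$. For $v\in V$ let $j<k$ be the largest integer with $jr\in I(v)$. Then $\Phi_{jr}(v)\in W_r$ for almost every such $v$. By Theorem \ref{thm:liouville},
\[
\cL(V)\le k\,\cL(W_{T/k})\to0\qquad\text{as }k\to\infty.
\]
A geodesic which ends outside $\partial M$ stays, from some rational time on, in a member of a fixed compact exhaustion of $M\setminus\partial M$. The claim follows from Theorem \ref{thm:liouville}, rescaling and time reversal.
\end{proof}

\section{Differentiability of transport maps}

We use the following result, which Bru\`e--Semola obtain in their proof of the constancy of dimension \cite[Sections 2 and 3]{BS20}.

\begin{thm*}[Bru\`e--Semola]
Let $(\mu_t)$ be a $W_2$-geodesic whose endpoints have bounded densities and bounded supports. Then the optimal map between any two interior times is Lusin--Lipschitz.
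\end{thm*}

They state the estimate on $M\times\R^3$, for the reciprocal of a modified Green function. Near almost every point this function is asymptotic to a positive multiple of the $(n+1)$-th power of the distance, which gives the form above. We remove the restriction to interior times.

\begin{lem}\label{lem:extension}
Let $\mu_0,\mu_1\in\mathcal P_2(M)$ be absolutely continuous. Their optimal dynamical coupling is a countable sum of mutually singular parts, each of which is the restriction to $[0,1]$ of an optimal dynamical coupling on some interval $[-\delta,1+\delta]$. The endpoint measures of these extensions can be taken to have bounded densities and bounded supports.
\end{lem}

\begin{proof}
After a decomposition we may assume that the optimal coupling has compact support $\Gamma$. Choose a continuous Kantorovich potential $h$ on the second projection $Y$ of $\Gamma$, so that $\varphi=\min_{y\in Y}(c_y-h(y))$ satisfies $\varphi(x)+h(y)=c(x,y)$ on $\Gamma$.

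By (L1), Corollary \ref{cor:touch} applies to $\min\{\varphi,R\}$ for large $R$. After another decomposition there are $t>0$ and a measurable map $w$ such that $\varphi+c_{w(x)}/t$ is minimal at $x$ for almost every $(x,y)\in\Gamma$. Put $g(p)=\min_M(\varphi+c_p/t)$. For $p\in M$ and $y\in Y$,
\[
\frac{c(p,y)}{1+t}=\min_M\Big(\frac{c_p}t+c_y\Big)\ge g(p)+h(y).
\]
If $(x,y)\in\Gamma$ and $p=w(x)$, then equality holds and the minimum is attained at $x$. Hence the pairs $(w(x),y)$ are $c$-cyclically monotone, and $x$ divides a geodesic between them in the ratio $t:1$. This extends the coupling to $[-t,1]$.

Since $\mu_1\ll\m$, the same argument applies to the reverse of the extended coupling and extends it beyond time $1$. By (G3), applied forwards and backwards from time $0$, all interior marginals of the result are absolutely continuous. Shorten the interval and decompose once more to make the endpoint densities and supports bounded.
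\end{proof}

\begin{thm}\label{thm:maps}
Let $\mu_0=\rho_0\vol$ and $\mu_1=\rho_1\vol$ belong to $\mathcal P_2(M)$. Then the optimal map $T$ from $\mu_0$ to $\mu_1$ is Lusin--Lipschitz. For $\mu_0$-almost every $x$, its approximate differential $d_xT:T_xM\to T_{T(x)}M$ is invertible and
\[
\rho_0(x)=\rho_1(T(x))\,|\det d_xT|.
\]
\end{thm}

\begin{proof}
For each part in Lemma \ref{lem:extension} the times $0$ and $1$ are interior, so $T$ is Lusin--Lipschitz. By (G3), applied to the reversed transport, $T$ is injective on a set of full $\mu_0$-measure. The area formula in charts gives the equation. Since $\rho_0>0$ holds $\mu_0$-almost everywhere, the determinant does not vanish.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:obstacle} and Lemma \ref{lem:taylor}}

\begin{proof}[Proof of Lemma \ref{lem:obstacle}]
Let $\chi\in\cD$ be a non-negative cut-off function which equals $1$ on $B_R(o)$ and is supported in $B_{R+1}(o)$. By the Leibniz rule, $\Delta(\chi f)\ge-C$ and $\Delta(\chi g)\le C$ on $M$. Let $\psi$ minimize the Dirichlet energy among the functions with $\chi f\le\psi\le\chi g$. The Lewy--Stampacchia inequality for the double obstacle problem \cite{GM15} states that
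\[
\Delta(\chi f)\wedge0\le\Delta\psi\le\Delta(\chi g)\vee0.
\]
Thus $|\Delta\psi|\le C$. The function $\psi$ has compact support and is Lipschitz by (L3).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:taylor}]
Fix a chart $(U_i,\pi)$ and put $h=|\Hess\psi|+\sum_j|\Hess\pi^j|\in L^2$. For $a\in\R^n$ let $u_a=\psi-a\cdot\pi$. By (L4),
\[
|\nabla|\nabla u_a||\le(1+|a|)h.
\]
By (C1) we can write $\nabla\psi=\sum_ja_j(\cdot)\nabla\pi^j$ on $U_i$ with measurable coefficients. Almost every $x\in U_i$ is a density point of $U_i$, is a point of approximate continuity of these coefficients, and satisfies $\sup_{r\le2}\fint_{B_r(x)}h\,d\m<\infty$. Fix such a point and put $u=u_{a(x)}$. Since all gradients involved are bounded,
\[
\fint_{B_r(x)}|\nabla u|\,d\m\to0\qquad\text{as }r\to0.
\]
By the Poincar\'e inequality, the means of $|\nabla u|$ on $B_r(x)$ and $B_{r/2}(x)$ differ by at most $Cr$. Summing over dyadic radii gives $\fint_{B_r(x)}|\nabla u|\,d\m\le Cr$. A second application of the Poincar\'e inequality bounds the mean oscillation of $u$ on $B_{2r}(x)$ by $Cr^2$ for small $r$. By (L3), the slope of $u$ on $B_r(x)$ is at most $Cr$. Hence $|u-u(x)|\le Cd_x^2$ near $x$, and on all of $M$ because $u$ is bounded. This is the claim, with $v$ defined by $\langle v,\cdot\rangle_x=a(x)$.
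\end{proof}

\end{document}
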